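\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cD}{\mathcal{D}}

\title{Nearly Tight Hardness for A Priori TSP with Explicit Scenarios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the a priori traveling salesman problem, one tour of a metric space is fixed in advance and is then shortcut to a random set of active points. The goal is to minimize the expected length. An $O(\log n)$-approximation is known for every distribution, and constant approximations are known when the points are active independently. It has been open whether a constant approximation exists when the distribution is given as an explicit list of scenarios. We show that it does not: unless $\mathbf{NP}\subseteq\mathbf{BPTIME}(n^{O(\log\log n)})$, every polynomial-time algorithm has ratio $\Omega(\log n/\log\log n)$. This determines the approximability of the problem up to a factor of $O(\log\log n)$. The same lower bound holds for the a priori traveling repairman problem.
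\end{abstract}

\section{Introduction}

A route often has to be planned before the list of stops is known. Suppose a courier serves $n$ addresses, only some of which need a visit on a given day. The courier fixes one ordering of all the addresses and each day skips those without a delivery. The records of past days are available, and they may show strong correlations between addresses. Can we find an ordering that is nearly the best possible for those records?

This is the \emph{a priori traveling salesman problem}, introduced by Jaillet~\cite{Jaillet}. Schalekamp and Shmoys~\cite{SS} used tree embeddings~\cite{FRT} to give a randomized $O(\log n)$-approximation that does not look at the distribution at all. When points are active independently, constant approximations were given by Shmoys and Talwar~\cite{ST} and by Garg \emph{et al.}~\cite{GGLS}, and Blauth \emph{et al.}~\cite{BNPV} brought the ratio below $3.1$.

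For correlated distributions, Gorodezky \emph{et al.}~\cite{GKSS} proved an $\Omega(\log n)$ lower bound for deterministic algorithms that can only draw samples. That bound comes from the algorithm's lack of information, so it does not apply when the distribution is written down in the input. This explicit setting is called the \emph{scenario model}. Van Ee, van Iersel, Janssen and Sitters~\cite{EIJS} showed that it is APX-hard, gave constant approximations for several special cases, and left open whether there is one in general. As far as we know, no super-constant hardness has been shown.

In this paper we answer the question negatively. In the worst case, complete knowledge of the distribution improves on the ratio of the oblivious algorithm by at most an $O(\log\log n)$ factor.

\subsection{Problem Definition and Results}

The input is a metric space $(P,d)$ with $n$ points and a list of subsets of $P$, called \emph{scenarios}, each with a probability. A solution is a cyclic order of $P$, called the \emph{master tour}. Its cost in a scenario is the length of the cycle that visits the points of the scenario in this order. The objective is the expected cost. An algorithm is compared with the best master tour.

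Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $\kappa>0$ such that a priori TSP in the scenario model has no polynomial-time $(\kappa\log n/\log\log n)$-approximation, deterministic or randomized, unless $\mathbf{NP}\subseteq\mathbf{BPTIME}(n^{O(\log\log n)})$. This holds even with $O(n\log n)$ equally likely scenarios, each of size $\log^{O(1)}n$.
\end{theorem}

\noindent\textbf{Remark:} In our instances, distances between distinct points are integers from $1$ to some $g=\Theta(\log n/\log\log n)$. Every master tour is therefore a $g$-approximation, and the theorem says that this trivial guarantee is optimal up to a constant on these instances. For general metrics, we do not close the remaining $\log\log n$ gap.

In the \emph{a priori traveling repairman problem}~\cite{ES}, the metric has a root and a solution is a linear order of the other points. In each scenario we start at the root and visit the active points in this order, and we pay the sum of the arrival times. A constant approximation is known for independent activation~\cite{NGN}.

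\begin{theorem}\label{thm:latency}
Theorem~\ref{thm:main} also holds for the a priori traveling repairman problem.
\end{theorem}

\subsection{Our Techniques}

\noindent\textbf{Removing the metric.}
Each scenario in our instances consists of two clusters, which we think of as two colors. Points of the same color are at distance $1$, and points of different colors are at distance $g$. The cost of a master tour is then governed by the number of color changes along it. The colors of different scenarios may contradict one another. However, if the scenarios overlap without forming short cycles, a single metric realizes all of them. We arrange this by random sparsification, in the manner of Andrews' hardness proof for buy-at-bulk network design~\cite{Andrews}. Interleaving two distant sets is also the source of cost in lower bounds for universal TSP~\cite{GKSS,BCK}.

\smallskip
\noindent\textbf{Hiding a good order.}
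We start from a two-prover game with linear constraints. A point carries two linear functions $X$ and $T$ of a prover's answer $a$. A scenario masks the color of the point inside the bit $T(a)$, using a random function of the string $Xa$ and of the other prover's answer. Given a good strategy, we sort the points by $(Xa,T(a))$, and every scenario sees long stretches of one color on average. We make $Xa$ several times longer than $a$. This makes the mask uniformly random, so a point reveals nothing about the other prover's question, and the construction remains small.

\smallskip
\noindent\textbf{Decoding an order.}
Conversely, we show that an order with few color changes has many short intervals on which some $Xa$ takes one value unusually often. Such an interval suggests the answer $a$. The difficulty is that different intervals may suggest different answers, and that each question divides the order into intervals in its own way. We name each interval by a dyadic position inside it, and let the provers agree on a name by correlated sampling.

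\subsection{Related Work}

In \emph{universal} TSP, the master tour is compared with the best tour for each active set separately. Logarithmic lower bounds are known for that comparison~\cite{GKSS,BCK}. They show that a good master tour may fail to exist, whereas we show that it is hard to find one when it does exist.

Guruswami \emph{et al.}~\cite{GHMRC} derived strong hardness for ordering constraint problems of constant arity from unique games. Like them, we coarsen an order into intervals, but our constraints have growing arity. The use of linear functions in place of long codes for a game with linear constraints goes back to Khot~\cite{Khot}. Masking bits by random functions attached to the labels of a constraint problem appears in Hirahara's hardness results for learning~\cite{Hirahara}. Naming an interval by a dyadic position is related to algorithms for the private interior point problem~\cite{BNSV}.

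\subsection{Roadmap}

Section~\ref{sec:general} turns a distribution over colored sets into a metric instance. Section~\ref{sec:game} describes the game we reduce from. Section~\ref{sec:distribution} constructs the distribution and analyzes it. Section~\ref{sec:hardness} proves the two theorems, and Section~\ref{sec:conclusion} lists open questions. Logarithms are base $2$ unless written $\ln$.

\section{A General Reduction from Colored Samples to Metrics}\label{sec:general}

A \emph{sample} on a set $P$ is a sequence of $k$ \emph{slots}, each holding a point of $P$ and a color in $\{0,1\}$. Given a linear order $\prec$ on $P$, sort the slots of a sample $s$ by their points, breaking ties by slot index. Let $\alt(\prec,s)$ be the number of consecutive pairs with different colors. Deleting slots never increases this number, and inserting a slot increases it by at most $2$.

\begin{theorem}\label{thm:general}
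Let $P=P_0\times[D]$, $n=|P|$ and $M=\lceil 100n\ln n\rceil$, and let $g$ be a positive integer. Call the second coordinate of a point its \emph{copy index}. Suppose a distribution $\cD$ on samples has the following properties:
\begin{itemize}
\item The point in each slot is uniformly distributed on $P$.
\item The $k$ copy indices are independent of each other and of the rest of the sample.
\item $D\ge 1000\,gk^2(Mk^2/n)^{g}$.
\end{itemize}
From $M$ independent draws from $\cD$, one can compute in polynomial time a subfamily $\mathcal S$ of the draws and a metric $d$ on $P$ with values in $\{0,\dots,g\}$ such that:
\begin{enumerate}
\item Every $s\in\mathcal S$ has $k$ distinct points. Two of them are at distance $1$ if they have the same color in $s$, and at distance $g$ otherwise.
\item If some order has $\E_{s\sim\cD}\alt(\prec,s)\le 4k/g$, then with probability at least $0.9$ it satisfies $\sum_{s\in\mathcal S}\alt(\prec,s)\le 40kM/g$.
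\item If every order has $\E_{s\sim\cD}\alt(\prec,s)\ge k/4$, then with probability at least $0.9$ every order satisfies $\sum_{s\in\mathcal S}\alt(\prec,s)\ge kM/16$.
\end{enumerate}
\end{theorem}

\begin{proof}
A \emph{short cycle} consists of distinct draws $s_1,\dots,s_\ell$, where $1\le\ell\le g$, and two distinct slots in each, called its entry and its exit. We require that the exit of $s_h$ and the entry of $s_{h+1}$ hold the same point, with indices taken cyclically. Let $\mathcal S$ consist of the draws that lie on no short cycle. The case $\ell=1$ shows that these have distinct points.

Form a graph on $P$ by joining two points whenever they have the same color in some member of $\mathcal S$. Let $d$ be the minimum of $g$ and the distance in this graph. This is a metric.

Suppose two points with different colors in $s\in\mathcal S$ are at distance less than $g$. Take a shortest path between the two color classes of $s$. It has no interior vertex in $s$, so each of its at most $g-1$ edges comes from a member of $\mathcal S$ other than $s$. In the bipartite incidence graph of points and draws, this gives a walk that avoids $s$ and joins two distinct points of $s$. A simple path inside this walk, together with $s$, is a short cycle. This contradiction proves the first claim. The second claim is Markov's inequality.

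For the third claim, Hoeffding's inequality shows that a fixed order has total alternation less than $kM/8$ over all $M$ draws with probability at most $e^{-M/32}\le n^{-3n}$. With probability at least $0.99$, this happens for none of the $n!$ orders.

It remains to bound the number of discarded draws. Fix $s_1$ and $\ell$. There are at most $M^{\ell-1}k^{2\ell}$ choices for the other draws and for the slots. Reveal the draws in order. Each of the first $\ell-1$ required equalities holds with conditional probability $1/n$, because the entry of a fresh draw is uniform. The last holds with conditional probability at most $1/D$, because the earlier equalities do not involve the copy index of the exit of $s_\ell$. So $s_1$ is discarded with probability at most
\[
\sum_{\ell=1}^{g}\frac{k^2}{D}\left(\frac{Mk^2}{n}\right)^{\ell-1}\le\frac1{1000}.
\]
With probability at least $0.98$, at most $M/16$ draws are discarded. In that case the total alternation of any order falls by at most $kM/16$.
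\end{proof}

\section{A Game with Linear Constraints}\label{sec:game}

We use the following theorem of Harsha, Khot, Lee and Thiruvenkatachari, which sharpens the error terms in H{\aa}stad's hardness result for linear equations~\cite{Hastad}.

\begin{theorem}[\cite{HKLT}]\label{thm:lin}
For every constant $c$, there is a randomized polynomial-time reduction from SAT to the following gap problem. Given $N$ linear equations over $\F$, each with at most three variables, decide whether some assignment satisfies at least a $1-\log^{-c}N$ fraction of them, or every assignment satisfies at most a $1/2+\log^{-c}N$ fraction.
\end{theorem}

We may assume that $N$ is large and that every equation has exactly three distinct variables. Indeed, a shorter equation can be padded with private variables $z$, each forced to be zero by the equations $z+z_1+z_2=z+z_1+z_3=z+z_2+z_3=0$. This replaces one equation by at most ten. Taking $c=3$, it is therefore hard to distinguish the following cases:
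\begin{itemize}
\item \textsc{Yes}: some assignment violates at most a $\log^{-2}N$ fraction of the equations.
\item \textsc{No}: every assignment violates at least a $1/30$ fraction.
\end{itemize}

For an integer $t$, consider the $t$-fold repetition of the usual equation-versus-variable game. Let $U$ be the set of $t$-tuples of equations and $V$ the set of $t$-tuples of variables. Join $u\in U$ to $v\in V$ if $v_h$ occurs in $u_h$ for every $h$. Each $u$ has $3^t$ neighbors. Throughout, random vertices and random neighbors are distributed according to a uniformly random edge.

A label for $u$ is a solution of each of its $t$ equations separately. A label for $v$ is a bit for each of its $t$ entries. An edge is satisfied if the two labels agree in all $t$ positions. Let $\val$ be the largest fraction of edges satisfied by a labeling. In the \textsc{Yes} case, $\val\ge 1-t\log^{-2}N$. In the \textsc{No} case, the unrepeated game has value at most $1-1/90$ and at most four answers per prover. Raz's parallel repetition theorem~\cite{Raz} then gives $\val\le 2^{-c_0t}$ for an absolute constant $c_0>0$.

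The four solutions of an equation form an affine plane, which we identify with $\F^2$. To make the constraints linear, put
\[
A=(\F^2)^t\times\F,\qquad B=\F^t\times\F,
\]
and write $e(\cdot)$ for the last coordinate in either space. The \emph{labels} are the vectors with last coordinate $1$. Each edge has a linear map $\pi_{uv}:A\to B$ with $e(\pi_{uv}a)=e(a)$, and labels $a,b$ satisfy the edge exactly when $\pi_{uv}a=b$.

For the rest of the paper, let
\[
\sigma=10^{-4},\qquad C=(12t)^{18}.
\]

\begin{observation}\label{obs:smooth}
Fix $u$ and a distribution on its labels in which each label has probability at most $1/C$. Then, for a random neighbor $v$,
\[
\E_v\max_b\Pr_a[\pi_{uv}a=b]\le\sigma.
\]
\end{observation}

\begin{proof}
Two distinct solutions of an equation agree on exactly one variable. So if labels $a,a'$ differ on $h$ equations, then $\Pr_v[\pi_{uv}a=\pi_{uv}a']=3^{-h}$. At most $(4t)^{18}$ labels differ from a given one on at most $18$ equations. For independent $a,a'$, we get
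\[
\E_v\sum_b\Pr_a[\pi_{uv}a=b]^2=\Pr_{v,a,a'}[\pi_{uv}a=\pi_{uv}a']\le\frac{(4t)^{18}}{C}+3^{-18}\le\sigma^2.
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{A Hard Distribution of Colored Samples}\label{sec:distribution}

In this section we construct the distribution to which Theorem~\ref{thm:general} will be applied. Let $g$ be the largest power of two that is at most $\log N$.

\begin{theorem}\label{thm:distribution}
From the system of equations one can construct, in time $N^{O(\log\log N)}$, a sampler for a distribution $\cD$ that satisfies the hypotheses of Theorem~\ref{thm:general}, with $g\le k\le g^{O(1)}$ and $\log n=\Theta(g\log g)$, such that:
\begin{itemize}
\item In the \textsc{Yes} case, some order has $\E_{s\sim\cD}\alt(\prec,s)\le 4k/g$.
\item In the \textsc{No} case, every order has $\E_{s\sim\cD}\alt(\prec,s)\ge k/4$.
\end{itemize}
\end{theorem}

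\subsection{The Construction}

Set $t=\lceil 3/c_0\rceil\log g$, so that $|A|=g^{O(1)}$ and, in the \textsc{No} case, $\val\le g^{-3}$. Let $\gamma=\sigma/(3|A|^2)$, and let $q=2^m$ be the smallest power of two with
\begin{equation}\label{eq:q}
q\ge\frac{64g|A|^2}{\sigma\gamma^2}.
\end{equation}
Let $k=gq$ and $K=64k$. Finally, let $D=g^{c_1g}$ for a sufficiently large integer constant $c_1$. Both $q$ and $K$ divide $D$.

A \emph{point} is a tuple $\omega=(u,X,T,c)$, where $u\in U$, $X:A\to\F^m$ is an injective linear map, $T:A\to\F$ is a linear map, and $c\in[D]$ is the copy index. Let $P$ be the set of all points, $P_u$ the set of points with first entry $u$, and $\mu_u$ the uniform probability measure on $P_u$. All the sets $P_u$ have the same size, which is a multiple of $D$.

A sample from $\cD$ is generated as follows.
\begin{enumerate}
\item Choose a random $v\in V$, a uniform vector $\lambda\in\F^m$, and a uniform linear map $S:B\to\F$.
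\item Independently for each of the $k$ slots, choose a random neighbor $u$ of $v$, a uniform injective $X$, a uniform copy index $c$, and a uniform color $i\in\F$. The slot holds the color $i$ and the point $(u,X,T,c)$, where
\begin{equation}\label{eq:mask}
T(a)=\lambda\cdot Xa+S(\pi_{uv}a)+i\,e(a)\qquad\text{for all }a\in A.
\end{equation}
\end{enumerate}

We check the hypotheses of Theorem~\ref{thm:general}. In each slot, $u$ is uniform. Since $X$ is injective, $a\mapsto\lambda\cdot Xa$ is a uniform linear map, even after conditioning on $v,S,u,X,c,i$. Hence the point is uniform on $P$. The copy indices are independent by construction. Next,
\[
D\le n\le N^t\,2^{(m+1)(2t+1)}D,
\]
so $\log n=\Theta(g\log g)$. For large $N$ we thus have $Mk^2/n\le g^2k^2$. Since $k=g^{O(1)}$ with an exponent independent of $c_1$, the required lower bound on $D$ holds when $c_1$ is large enough.

\subsection{Completeness}

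In the \textsc{Yes} case, take a labeling $(a_u),(b_v)$ that violates at most a $t\log^{-2}N\le 1/g$ fraction of the edges. Give the point $(u,X,T,c)$ the \emph{key} $(Xa_u,T(a_u))$. There are at most $2q$ keys. Order $P$ so that points with equal keys are consecutive.

Call a slot \emph{faulty} if its edge $uv$ is violated. By \eqref{eq:mask}, the color of any other slot is
\[
T(a_u)+\lambda\cdot Xa_u+S(b_v).
\]
Within one sample, this depends only on the key. So the slots that are not faulty have fewer than $2q$ color changes. The expected number of faulty slots is at most $k/g$. Therefore $\E\alt(\prec,s)\le 2q+2k/g=4k/g$.

\subsection{Soundness}

Now assume the \textsc{No} case, and fix any order on $P$. We divide it into intervals in two ways.
\begin{itemize}
\item For each $u$, split $P_u$ into $K$ consecutive \emph{blocks} of equal size.
\item For each $v$, split the union of the sets $P_u$ over the neighbors $u$ of $v$ into $K$ consecutive \emph{cells} of equal size.
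\end{itemize}
Thus every cell $I$ of $v$ has $\E_u\mu_u(I)=1/K$, where $u$ is a random neighbor of $v$. Our goal is to show that the cell of a slot says little about its color.

An \emph{incidence} is a pair $(\omega,a)$ consisting of a point $\omega=(u,X,T,c)$ and a nonzero vector $a\in A$. We give it mass $1/|P_u|$. For nonzero $a\in A$ and nonzero $j\in\F^m$, let $E_{a,j}$ be the set of points with $Xa=j$. Say that $(a,j)$ is \emph{dense} in a block $J$ of $u$ if
\[
\mu_u(J\cap E_{a,j})\ge\gamma/K.
\]
An incidence $(\omega,a)$ is \emph{sparse} if $(a,Xa)$ is not dense in the block of $\omega$. If a point has incidences that are not sparse, choose one of them and call it \emph{primary}, and call the others \emph{surplus}. If $(\omega,a)$ is primary, we call $a$ the \emph{primary vector} of $\omega$. This classification does not depend on $v$.

For a cell $I$ of $v$, a vector $b\in B$, and a nonzero $j\in\F^m$, consider the incidences $(\omega,a)$ with
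\begin{equation}\label{eq:incidences}
\omega\in I\cap P_u,\qquad \pi_{uv}a=b,\qquad Xa=j.
\end{equation}
Let $p_I(b,j)$, $p'_I(b,j)$ and $p''_I(b,j)$ be the masses of the primary, surplus and sparse incidences among these, respectively, each averaged over a random neighbor $u$ of $v$. Because $X$ is injective, a point has at most one incidence satisfying \eqref{eq:incidences}. So each of these three numbers is at most $1/K$. Because a point has at most one primary incidence, we also have
\begin{equation}\label{eq:primary}
\sum_{b,j}p_I(b,j)\le 1/K.
\end{equation}

The next lemma shows that only the primary incidences matter.

\begin{lemma}\label{lem:errors}
For every $v$, summing over its cells $I$,
\[
\sum_{I,b,j}p'_I(b,j)^2\le\frac{\sigma}{K}
\qquad\text{and}\qquad
\sum_{I,b,j}p''_I(b,j)^2\le\frac{\sigma}{K}.
\]
\end{lemma}

\begin{proof}
The incidences in a block have total mass at most $|A|/K$. Hence at most $|A|/\gamma$ pairs are dense in it. Distinct nonzero vectors over $\F$ are linearly independent, so for $(a,j)\ne(a',j')$,
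\[
\mu_u(E_{a,j}\cap E_{a',j'})\le\frac1{(q-1)(q-2)}\le\frac2{q^2}.
\]
A point with $h\ge1$ incidences that are not sparse has $h-1\le\binom h2$ surplus incidences. So the surplus mass in $P_u$ is at most
\[
K\cdot\frac12\left(\frac{|A|}{\gamma}\right)^2\cdot\frac2{q^2}
=\frac{64g|A|^2}{\gamma^2q}\le\sigma,
\]
by \eqref{eq:q}. Thus $\sum_{I,b,j}p'_I(b,j)\le\sigma$. Each term is at most $1/K$, which gives the first bound.

The set $I\cap P_u$ is an interval of $P_u$, so it meets at most $K\mu_u(I)+2$ blocks. The average of this bound over $u$ is $3$. For fixed $(a,j)$, each block contributes sparse mass at most $\gamma/K$. Hence $p''_I(b,j)\le 3|A|\gamma/K$. Also $\sum_{I,b,j}p''_I(b,j)\le|A|$. The second sum is therefore at most $3|A|^2\gamma/K=\sigma/K$.
\end{proof}

The value of the game enters only through the following lemma, whose proof we defer to Section~\ref{sec:decoding}.

\begin{lemma}\label{lem:decoding}
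In the \textsc{No} case,
\[
\E_v\sum_I\ \max_{b:\,e(b)=1}\ \max_j\ p_I(b,j)\le3\sigma.
\]
\end{lemma}

Given $v,\lambda,S$, let $\nu_i(I)$ be the probability that a slot lies in the cell $I$ of $v$, conditioned on its having color $i$.

\begin{lemma}\label{lem:fourier}
With expectations over $v,\lambda,S$, and for each color $i$,
\[
\E\sum_I\nu_i(I)^2\le\frac5K
\qquad\text{and}\qquad
\E\sum_I|\nu_0(I)-\nu_1(I)|\le\frac1{10}.
\]
\end{lemma}

\begin{proof}
For linear maps $T,T':A\to\F$, the sum $\sum_{a\in A}(-1)^{T(a)+T'(a)}$ equals $|A|$ if $T=T'$ and is zero otherwise. There are $|A|$ such maps. By \eqref{eq:mask},
\[
\nu_i(I)=\E_u\ \E_{\omega\sim\mu_u}\left[\mathbf 1_I(\omega)\sum_{a\in A}(-1)^{T(a)+\lambda\cdot Xa+S(\pi_{uv}a)+i\,e(a)}\right].
\]
The term $a=0$ contributes $1/K$. Group the other terms by $b=\pi_{uv}a$ and $j=Xa\ne0$. This gives
\begin{equation}\label{eq:expansion}
\nu_i(I)=\frac1K+\sum_{b\in B}\sum_{j\ne0}(-1)^{\lambda\cdot j+S(b)+i\,e(b)}H_I(b,j).
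\end{equation}
Here $H_I(b,j)$ is the mass of the incidences in \eqref{eq:incidences}, taken with signs $(-1)^{T(a)}$ and averaged over $u$. It does not depend on $\lambda$, $S$ or $i$, and
\[
H_I(b,j)^2\le3\bigl(p_I(b,j)^2+p'_I(b,j)^2+p''_I(b,j)^2\bigr).
\]

The functions $(\lambda,S)\mapsto(-1)^{\lambda\cdot j+S(b)}$ are orthonormal. By \eqref{eq:primary} and Lemma~\ref{lem:errors},
\[
\E\sum_I\nu_i(I)^2=\frac1K+\E_v\sum_{I,b,j}H_I(b,j)^2\le\frac{1+3(1+2\sigma)}K\le\frac5K.
\]
In the difference $\nu_0(I)-\nu_1(I)$, only the terms of \eqref{eq:expansion} with $e(b)=1$ survive. Using Lemma~\ref{lem:decoding} as well,
\[
\E\sum_I(\nu_0(I)-\nu_1(I))^2
=4\E_v\sum_I\sum_{b:\,e(b)=1}\sum_jH_I(b,j)^2
\le\frac{12(3\sigma+2\sigma)}K.
\]
There are $K$ cells, so the Cauchy--Schwarz inequality bounds the second expectation in the statement by $\sqrt{60\sigma}<1/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distribution}]
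Only the \textsc{No} case remains. Given $v,\lambda,S$, the slots are independent, and the cell of each has distribution $\nu=(\nu_0+\nu_1)/2$. Call a slot \emph{fair} if it is the only slot in its cell $I$ and $|\nu_0(I)-\nu_1(I)|\le\nu(I)$.

By Lemma~\ref{lem:fourier}, the first condition fails with probability at most $k\E\sum_I\nu(I)^2\le5k/K<1/10$. The second fails with probability at most $\E\sum_I|\nu_0(I)-\nu_1(I)|\le1/10$. So the expected number of fair slots is at least $4k/5$.

Condition on $v,\lambda,S$ and on the cells of all the slots. This determines which slots are fair and how they are ordered. The colors remain independent. A fair slot in the cell $I$ has color $0$ with probability $\nu_0(I)/(2\nu(I))\in[1/4,3/4]$. Two consecutive fair slots therefore have different colors with probability at least $3/8$. Deleting the other slots cannot increase the alternation, so
\[
\E\alt(\prec,s)\ge\frac38\left(\frac{4k}5-1\right)\ge\frac k4.\qedhere
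\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:decoding}}\label{sec:decoding}

For each cell $I$ of each $v$, fix a label $b_I$ and a vector $j_I$ attaining the maximum in the lemma. For a neighbor $u$ of $v$, let $z_u(I)$ be the $\mu_u$-measure of the points in $I$ whose primary vector $a$ satisfies $\pi_{uv}a=b_I$ and $Xa=j_I$. Every such $a$ is a label, since $e(a)=e(b_I)=1$. We must show that, for a random edge $uv$,
\begin{equation}\label{eq:goal}
\E_{uv}\sum_Iz_u(I)\le3\sigma.
\end{equation}
We first show that large values of $z_u(I)$ can be truncated at little loss. We then give each cell a name that $u$ can guess without knowing $v$, and use these names to label the game.

\smallskip
\noindent\textbf{Truncation.}
Fix $u$ and $j\ne0$. List in order the points of $P_u$ whose primary vector $a$ is a label and satisfies $Xa=j$. Cut this list into consecutive \emph{runs} of measure $2C/q$, except that the last run may be shorter. This is possible because $q$ divides $|P_u|$. Call a run \emph{full} if its measure is $2C/q$.

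Since $\mu_u(E_{a,j})=1/(q-1)\le2/q$, each label is the primary vector of at most a $1/C$ fraction of a full run $R$. Define
\[
f_R(v)=\max_b\ \mu_u\{\omega\in R:\text{the primary vector $a$ of $\omega$ has }\pi_{uv}a=b\}.
\]
The runs do not depend on $v$. So Observation~\ref{obs:smooth} gives $\E_vf_R(v)\le\sigma\mu_u(R)$ for a random neighbor $v$ of $u$.

Among the runs for $j_I$ that meet a cell $I$, all except possibly the first and the last are full and contained in $I$. Hence
\[
z_u(I)\le\frac{4C}q+\sum_{\text{full }R\subseteq I}f_R(v).
\]
The runs of $u$, over all $j$, are disjoint, and each is contained in at most one cell of $v$. Writing $\bar z_u(I)=\min\{z_u(I),4C/q\}$, we obtain
\begin{equation}\label{eq:truncate}
\E_{uv}\sum_I\bigl(z_u(I)-\bar z_u(I)\bigr)\le\sigma.
\end{equation}

\smallskip
\noindent\textbf{Naming the cells.}
Identify the points with their positions $1,\dots,n$ in the order. The \emph{range} of a cell is the set of integers from its first point to its last. Let $2^h$ be the largest power of two that divides some integer in the range of $I$. The range contains only one multiple of $2^h$, since one of any two consecutive multiples is divisible by $2^{h+1}$. Call this multiple the \emph{name} $y_I$ of $I$. The cells of $v$ have disjoint ranges, so their names are distinct.

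For a point $\omega$, let
\[
Y(\omega)=\bigl\{2^h\lfloor\omega/2^h\rfloor,\ 2^h\lceil\omega/2^h\rceil\ :\ 0\le h\le\log n\bigr\}.
\]
Then $|Y(\omega)|\le Z:=2(\log n+1)$, and $y_I\in Y(\omega)$ for every $\omega\in I$.

For a label $a$, let $w_u(y,a)$ be the $\mu_u$-measure of the points $\omega$ that have primary vector $a$ and satisfy $y\in Y(\omega)$. Put $W_u(y)=\sum_aw_u(y,a)$. These numbers do not depend on $v$, and
\begin{equation}\label{eq:weights}
\sum_yW_u(y)\le Z,
\qquad
z_u(I)\le\sum_{a:\,\pi_{uv}a=b_I}w_u(y_I,a).
\end{equation}
Let $\tau=4CZ/(\sigma q)$. Call a cell $I$ \emph{heavy} for $u$ if $W_u(y_I)>\tau$, and \emph{light} otherwise. At most $Z/\tau$ cells of $v$ are heavy for $u$. So for every edge $uv$,
\begin{equation}\label{eq:heavy}
\sum_{I\text{ heavy}}\bar z_u(I)\le\frac Z\tau\cdot\frac{4C}q=\sigma.
\end{equation}

\smallskip
\noindent\textbf{Labeling the game.}
Give $u$ the distribution $\alpha_u(y)=W_u(y)/Z$, with the remaining probability on a dummy symbol. Give $v$ the uniform distribution $\beta_v$ on the names of its $K$ cells.

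We draw from all these distributions by correlated sampling~\cite{KT,Holenstein}. Take one infinite sequence of independent pairs $(y,\theta)$, with $y$ uniform on the union of the supports and $\theta$ uniform in $[0,1]$. Each vertex takes the first pair in which $\theta$ is less than its own probability of $y$. By considering the first pair accepted by at least one of $u$ and $v$, we see that both take $y$ with probability at least
\[
\frac{\min\{\alpha_u(y),\beta_v(y)\}}{\sum_{y'}\max\{\alpha_u(y'),\beta_v(y')\}}\ge\frac12\min\{\alpha_u(y),\beta_v(y)\}.
\]
If $v$ takes $y_I$, label it $b_I$. If $u$ takes $y$, label it $a$ with probability $w_u(y,a)/W_u(y)$. If $u$ takes the dummy symbol, label it arbitrarily.

Let $I$ be light for $u$. Since $W_u(y_I)\le\tau$ and $Z\le\tau K$,
\[
\min\{\alpha_u(y_I),\beta_v(y_I)\}\ge\frac{W_u(y_I)}{\tau K}.
\]
By \eqref{eq:weights}, the edge $uv$ is satisfied with probability at least $\sum_{I\text{ light}}z_u(I)/(2\tau K)$. No labeling satisfies more than a $\val$ fraction of the edges. Hence
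\begin{equation}\label{eq:light}
\E_{uv}\sum_{I\text{ light}}z_u(I)\le2\tau K\cdot\val=\frac{512\,CZg}{\sigma}\cdot\val\le\sigma.
\end{equation}
The last inequality holds for large $N$, because $\val\le g^{-3}$, $C=O(\log^{18}g)$ and $Z=O(g\log g)$.

Adding \eqref{eq:truncate}, \eqref{eq:heavy} and \eqref{eq:light} gives \eqref{eq:goal}. \qed

\section{Hardness Results for A Priori Routing}\label{sec:hardness}

Apply Theorem~\ref{thm:general} to the distribution of Theorem~\ref{thm:distribution}. Use the point sets of the samples in $\mathcal S$ as equally likely scenarios. There are at most $M=O(n\log n)$ of them, each of size $k=\log^{O(1)}n$. Since $\log n=\Theta(g\log g)$, we have $g=\Theta(\log n/\log\log n)$ and $n=N^{O(\log\log N)}$. As the scenarios are equally likely, we may compare total costs in place of expected costs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Cut a master tour at any point to obtain a linear order $\prec$. By the first claim of Theorem~\ref{thm:general}, its cost in the scenario $s$ lies between
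\[
g\cdot\alt(\prec,s)\qquad\text{and}\qquad k+g\cdot(\alt(\prec,s)+1).
\]
In the \textsc{Yes} case, with probability at least $0.9$, some master tour has total cost at most $kM+gM+40kM\le42kM$. In the \textsc{No} case, with probability at least $0.9$, every master tour has total cost at least $gkM/16$.

An algorithm with ratio less than $g/672$ therefore distinguishes the two cases. If its guarantee holds only in expectation, we lose another constant factor by Markov's inequality. Composing with Theorem~\ref{thm:lin} decides SAT with bounded error in time $N^{O(\log\log N)}$, where $N$ is polynomial in the size of the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:latency}]
Add a root at distance $g$ from every point. In the scenario $s$, each arrival time is at most $g+k+g\cdot\alt(\prec,s)$. So in the \textsc{Yes} case, with probability at least $0.9$, some order has total cost at most $42k^2M$.

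The point that follows the $h$th color change is reached at time at least $hg$. So the cost of $s$ is at least $g\cdot\alt(\prec,s)^2/2$. In the \textsc{No} case, with probability at least $0.9$, the Cauchy--Schwarz inequality shows that every order has total cost at least
\[
\frac g{2M}\left(\sum_{s\in\mathcal S}\alt(\prec,s)\right)^2\ge\frac{gk^2M}{512}.
\]
The gap is again $\Omega(g)$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that, unless $\mathbf{NP}\subseteq\mathbf{BPTIME}(n^{O(\log\log n)})$, the best ratio for a priori TSP in the scenario model lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$. The remaining factor arises because a point in our metric has polylogarithmically many neighbors at distance $1$. We do not know which end of this range is correct. It would also be desirable to obtain the lower bound from $\mathbf{P}\ne\mathbf{NP}$ alone.

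Our metrics are built to fit the scenarios and have no geometric structure. It remains open whether a priori TSP with explicit scenarios has a constant approximation in the Euclidean plane or in planar graphs.

\begin{thebibliography}{99}

\bibitem{Andrews}
M.~Andrews. Hardness of buy-at-bulk network design. In \emph{FOCS}, 2004.

\bibitem{BCK}
A.~Bhalgat, D.~Chakrabarty, and S.~Khanna. Optimal lower bounds for universal and differentially private Steiner trees and TSPs. In \emph{APPROX}, 2011.

\bibitem{BNPV}
J.~Blauth, M.~Neuwohner, L.~Puhlmann, and J.~Vygen. Improved guarantees for the a priori TSP. In \emph{ISAAC}, 2023.

\bibitem{BNSV}
M.~Bun, K.~Nissim, U.~Stemmer, and S.~Vadhan. Differentially private release and learning of threshold functions. In \emph{FOCS}, 2015.

\bibitem{EIJS}
M.~van Ee, L.~van Iersel, T.~Janssen, and R.~Sitters. A priori TSP in the scenario model. \emph{Discrete Applied Mathematics}, 250, 2018.

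\bibitem{ES}
M.~van Ee and R.~Sitters. The a priori traveling repairman problem. \emph{Algorithmica}, 80, 2018.

\bibitem{FRT}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{Journal of Computer and System Sciences}, 69(3), 2004.

\bibitem{GGLS}
N.~Garg, A.~Gupta, S.~Leonardi, and P.~Sankowski. Stochastic analyses for online combinatorial optimization problems. In \emph{SODA}, 2008.

\bibitem{GKSS}
I.~Gorodezky, R.~D. Kleinberg, D.~B. Shmoys, and G.~Spencer. Improved lower bounds for the universal and a priori TSP. In \emph{APPROX}, 2010.

\bibitem{GHMRC}
V.~Guruswami, J.~H{\aa}stad, R.~Manokaran, P.~Raghavendra, and M.~Charikar. Beating the random ordering is hard: Every ordering CSP is approximation resistant. \emph{SIAM Journal on Computing}, 40(3), 2011.

\bibitem{HKLT}
P.~Harsha, S.~Khot, E.~Lee, and D.~Thiruvenkatachari. Improved 3LIN hardness via linear label cover. In \emph{APPROX}, 2019.

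\bibitem{Hastad}
J.~H{\aa}stad. Some optimal inapproximability results. \emph{Journal of the ACM}, 48(4), 2001.

\bibitem{Hirahara}
S.~Hirahara. NP-hardness of learning programs and partial MCSP. In \emph{FOCS}, 2022.

\bibitem{Holenstein}
T.~Holenstein. Parallel repetition: Simplification and the no-signaling case. \emph{Theory of Computing}, 5, 2009.

\bibitem{Jaillet}
P.~Jaillet. A priori solution of a traveling salesman problem in which a random subset of the customers are visited. \emph{Operations Research}, 36(6), 1988.

\bibitem{Khot}
S.~Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. In \emph{FOCS}, 2001.

\bibitem{KT}
J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: Metric labeling and Markov random fields. \emph{Journal of the ACM}, 49(5), 2002.

\bibitem{NGN}
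F.~Navidi, I.~L. G{\o}rtz, and V.~Nagarajan. Approximation algorithms for the a priori traveling repairman. \emph{Operations Research Letters}, 48(5), 2020.

\bibitem{Raz}
R.~Raz. A parallel repetition theorem. \emph{SIAM Journal on Computing}, 27(3), 1998.

\bibitem{SS}
F.~Schalekamp and D.~B. Shmoys. Algorithms for the universal and a priori TSP. \emph{Operations Research Letters}, 36(1), 2008.

\bibitem{ST}
D.~B. Shmoys and K.~Talwar. A constant approximation algorithm for the a priori traveling salesman problem. In \emph{IPCO}, 2008.

\end{thebibliography}

\end{document}
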